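\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand\eps\varepsilon
\newcommand\E{\mathbb E}
\newcommand\G{\mathbb G}
\newcommand\R{\mathbb R}
\newcommand\Lat{\mathbb L}
\renewcommand\P{\mathbb P}
\newcommand\calF{\mathcal F}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\osc{\operatorname{osc}}

\title[No infinite cluster at criticality in 2D]{No infinite cluster at criticality in 2D: random-cluster and Potts models on arbitrary periodic planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the critical random-cluster model with $1\le q\le4$ has no infinite cluster, under any boundary conditions, on every doubly periodic planar graph with periodic couplings. Hence the spontaneous magnetisation of the Potts model with three or four colours vanishes at the critical point of every planar lattice. We assume no integrability, no self-duality, and no symmetry other than translations.

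The proof has two main parts. The first is a Russo--Seymour--Welsh theorem for free boundary conditions, valid for all $q\ge1$, which needs neither reflections nor rotations. The second turns a qualitative bound on crossing probabilities into a moment bound on the lengths of interfaces. It rests on a four-point inequality for loops, which we derive from the theory of Lorentzian polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

Baxter~\cite{Bax73} predicted that the planar Potts model has a continuous phase transition precisely when the number $q$ of colours is at most four. The threshold is expected to be \emph{universal}: it should not depend on the lattice. The published proofs for $2<q\le4$, however, are tied to lattices on which the critical point can be computed.

Glazman and Lammers~\cite{GL25} made the case for arguments that do not use integrability, and gave such a proof of continuity on the square lattice. Their proof still needs the self-dual point, at which the Baxter--Kelland--Wu (BKW) correspondence~\cite{BKW76} produces a six-vertex model with positive weights. On a general lattice, such as the kagome lattice, the critical point is unknown and the BKW weights are complex for $q<4$.

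This article proves continuity for $1\le q\le4$ on all doubly periodic planar graphs.

\subsection{Informal statement of the main results}

\subsubsection{Continuity of the phase transition}
Let $1\le q\le4$. On any doubly periodic planar graph with periodic couplings, neither the critical random-cluster configuration nor its dual has an infinite cluster (Theorem~\ref{thm:main}). In particular, the critical Potts model with at most four colours has a single Gibbs measure.

\subsubsection{Crossings without symmetry}
Let $q\ge1$, and consider the model with free boundary conditions on a large convex set. Then either all clusters are thin and aligned with one deterministic direction, or macroscopic circuits appear with uniformly positive probability (Theorem~\ref{thm:rsw}). The constants do not depend on the shape of the set.

\subsubsection{Circuits at criticality}
At the critical point, for $1\le q\le4$, the second alternative holds for arbitrarily large convex sets (Theorem~\ref{thm:circuits}).

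\subsection{Proof strategy}

\subsubsection{A four-point inequality}
The interfaces of the model are loops of weight $\sqrt q$. At $q=4$ this weight counts orientations, and we encode the orientations by a stable polynomial. Raising its coefficients to the power $p=\log_2\sqrt q$ gives a Lorentzian polynomial whenever $p\in[0,1]$. This is the only place where $q\le4$ enters. As a result, we can bound the probability that one loop visits four given edges by products of two-point functions.

\subsubsection{A finite-size criterion}
The same polynomial bounds the covariance of two edges, which shows that the free and wired measures agree. The four-point inequality then implies that the critical two-point function of the loops, summed over a dyadic annulus, is bounded from below. This does not yet exclude an infinite cluster: the dual could percolate while the primal clusters have heavy tails.

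\subsubsection{Gluing without a reflection}
A crossing estimate usually glues a path to its mirror image. We glue the lowest crossing of a strip to a \emph{translate} of an independent copy. If the two rarely meet, then the crossing lies below its own translates and is close to the graph of a function. Such graphs can be glued using the FKG inequality alone. It follows that, if the dual percolates, the primal clusters in every large convex set with free boundary conditions are thin.

\subsubsection{Slicing}
We repeatedly cut a large disc into slices parallel to its thin clusters. By the four-point inequality, the rare event that a cluster traverses a slice contributes little to the moments of the loop lengths. These moments therefore grow more slowly than any given power of the radius, which is incompatible with the finite-size criterion.

\subsection{Background}

\subsubsection{The order of the transition}
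On the square lattice, continuity for $1\le q\le4$ is due to Duminil-Copin, Sidoravicius, and Tassion~\cite{DST17}, with a second proof in~\cite{GL25}. Discontinuity for $q>4$ was proved in~\cite{DGHMT21,RS20}. Duminil-Copin, Li, and Manolescu~\cite{DLM18} extended both results to isoradial graphs with their canonical weights. Recent work on scaling limits~\cite{ADHLM26,HM26,OAI26b} also concerns square or isoradial lattices.

On a general doubly periodic planar graph, continuity is available at two values of $q$. For $q=2$ it follows from Chelkak's theory of s-embeddings~\cite{Che24}. For $q=1$ it is contained in the preprint~\cite{OAI26a} on quasi-transitive graphs. We use neither result.

\subsubsection{Crossing estimates}
Duminil-Copin and Tassion~\cite{DT20} classified the possible behaviours of the model on lattices with all symmetries of the square. K\"ohler-Schindler and Tassion~\cite{KT23} proved a Russo--Seymour--Welsh theorem for every positively associated measure with these symmetries. Under translation invariance alone, one has Sheffield's non-coexistence theorem~\cite{She05} and sharpness of the transition~\cite{DRT19}.

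\subsubsection{Ideas that we borrow}
Lorentzian polynomials were introduced by Br\"and\'en and Huh~\cite{BH20}. Their closure under powers of the coefficients appears there and in the work of Anari, Liu, Oveis Gharan, and Vinzant~\cite{ALOV24}. Gluing zero-free polynomials along edges goes back to Asano~\cite{Asa70}; see~\cite{CS22} for its use in counting orientations. Our four-point inequality is an analogue of the Lebowitz inequality~\cite{Leb74}, and our criterion is modelled on Simon's~\cite{Sim80}. Conditioning on the lowest crossing is Russo's idea~\cite{Rus78}. Closing a circuit with two paths that pass on opposite sides of a box comes from~\cite{GKR88}. The moment bound is in the spirit of hyperscaling~\cite{BCKS99}.

\subsection{Organisation of the paper}
Section~\ref{sec:def} contains the formal statements. Section~\ref{sec:ineq} proves the correlation inequalities, and Section~\ref{sec:criterion} the finite-size criterion. Section~\ref{sec:rsw} proves Theorem~\ref{thm:rsw} and does not depend on the two preceding sections. Section~\ref{sec:cont} proves Theorems~\ref{thm:main} and~\ref{thm:circuits}.

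\section{Definitions and formal statements}\label{sec:def}

\subsection{The random-cluster model}

A \emph{lattice} is a connected graph $\G$ with edge set $E$, drawn in $\R^2$ with piecewise linear non-crossing edges, and invariant under a group $\Lat$ of translations generated by two independent vectors. We require that only finitely many edges meet each bounded set. Multiple edges and self-loops are allowed, so the dual $\G^*$ is a lattice too.

We rescale so that all edges, all dual edges, and a fundamental parallelogram of $\Lat$ have diameter at most $1/10$. When measuring distances, we identify an edge with the point at which it crosses its dual. Write $B_r(z)$ for the closed disc of radius $r$ around $z$, and $B_r:=B_r(0)$.

\begin{definition}[Random-cluster model]
Let $q\ge1$ and let $(v_e)_{e\in E}$ be positive $\Lat$-invariant weights. For a finite set $D\subset E$, the \emph{free measure} on $\{0,1\}^D$ is
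\[
 \phi^0_D(\omega)\propto q^{k(\omega)}\prod_{e\in D}v_e^{\omega_e},
\]
where $k(\omega)$ counts the clusters formed by the open edges on the endpoints of $D$. Edges outside $D$ are declared closed. The \emph{wired measure} $\phi^1_D$ is defined in the same way after identifying all vertices incident to $E\setminus D$. For a bounded set $U\subset\R^2$, we write $\phi^0_U$ for the free measure on the edges contained in $U$.
\end{definition}

Fix positive $\Lat$-invariant couplings $(J_e)$. A subscript $\beta$ refers to the weights $v_e=e^{\beta J_e}-1$. We use the following standard facts; see~\cite[Chapters 3--6]{Gri06}.
\begin{enumerate}
\item The measures satisfy the FKG inequality, also after conditioning on the states of finitely many edges. They increase when more boundary vertices are wired together, and $\phi^0_D$ increases with $D$.
\item (Finite energy.) Given all other edges, the probability that an edge is open is bounded away from $0$ and $1$.
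\item The limits $\phi^0$ and $\phi^1$ as $D\nearrow E$ exist and are ergodic. The maps $\beta\mapsto\phi^0_\beta$ and $\beta\mapsto\phi^1_\beta$ are increasing, are left- and right-continuous respectively, and agree outside a countable set.
\item (Duality.) The dual of $\phi^1$ is the free measure on $\G^*$ with weights $q/v_e$.
\item There is $\beta_c\in(0,\infty)$ such that an infinite cluster exists almost surely for $\beta>\beta_c$, and almost surely does not exist for $\beta<\beta_c$.
\end{enumerate}
We also need one form of the Markov property. For a finite set $\Lambda\subset D$, let $\Lambda^\circ$ be the random set of edges of $\Lambda$ neither of whose endpoints is connected to an endpoint of an edge in $D\setminus\Lambda$. Under $\phi_D^0$,
\begin{equation}\label{eq:markov}
 \text{given $\Lambda^\circ$, the configuration on $\Lambda^\circ$ has law $\phi^0_{\Lambda^\circ}$.}
\end{equation}
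The same holds under $\phi^0$ and $\phi^1$, with $D=E$.

\subsection{Continuity of the phase transition}

\begin{theorem}[No infinite cluster at criticality]\label{thm:main}
Let $1\le q\le4$. For every lattice and all positive periodic couplings, $\phi^0_{\beta_c}=\phi^1_{\beta_c}$, and almost surely neither the configuration nor its dual has an infinite cluster.
\end{theorem}

The spontaneous magnetisation of the Potts model at a vertex $o$ is $\phi^1_\beta(o\leftrightarrow\infty)$, which is right-continuous in $\beta$. For $q\in\{2,3,4\}$ it therefore tends to zero as $\beta\searrow\beta_c$, and the Potts model has a unique Gibbs measure at $\beta_c$.

\subsection{Crossing estimates}

A \emph{body} is a compact convex set $K=-K\subset\R^2$ with non-empty interior. For a linear form $f$ and a set $A\subset\R^2$, put $\osc_Af:=\sup_Af-\inf_Af$.

\begin{definition}[Thin clusters]
A body $K$ has \emph{$\eta$-thin clusters} if there is a linear form $f$ with $\max_Kf=1$ such that
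\[
 \phi^0_K(\text{some cluster $\mathcal C$ satisfies $\osc_{\mathcal C}f>\eta$})\le\eta.
\]
\end{definition}

\begin{theorem}[Crossings without symmetry]\label{thm:rsw}
Fix a lattice, periodic weights, $q\ge1$, and $\eta>0$. There is $c>0$ such that every body $K\supset B_{1/c}$ either has $\eta$-thin clusters or satisfies
\[
 \phi^0_{K/c}(\text{an open circuit surrounds $cK$})\ge c.
\]
\end{theorem}

\begin{theorem}[Circuits at criticality]\label{thm:circuits}
In the setting of Theorem~\ref{thm:main}, there are $c>0$ and bodies $K$ containing arbitrarily large discs such that
\[
 \phi^0_{K,\beta_c}(\text{an open circuit surrounds $cK$})\ge c.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:circuits} is weaker than the box-crossing property. We do not show that the bodies occur at every scale, nor that their eccentricity is bounded. We also do not address discontinuity for $q>4$.
\end{remark}

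\section{Correlation inequalities for loops}\label{sec:ineq}

\subsection{Loop models on four-regular graphs}

Consider a finite four-regular multigraph with vertex set $V$, and label the half-edges at each vertex by $1,2,3,4$. A configuration $\omega\in\{0,1\}^V$ pairs them at $u$ according to
\[
 \pi_1=\{1,2\}\{3,4\}\ \text{ if }\omega_u=1,\qquad \pi_0=\{1,4\}\{2,3\}\ \text{ if }\omega_u=0.
\]
This splits the edges into \emph{loops}; let $L(\omega)$ be their number. At most two loops visit each vertex. Given $n>0$ and positive weights $(x_u)$, define
\begin{equation}\label{eq:loop}
 \P(\omega):=\frac1Z\,n^{L(\omega)}\prod_{u\in V}x_u^{\omega_u},
 \qquad
 \tau(u,u'):=\P(\text{some loop visits $u$ and $u'$}).
\end{equation}

For the medial graph of a finite set $D\subset E$, we have $V=D$, and the loops are the interfaces between primal and dual clusters. By Euler's formula, $\phi^0_D$ is the measure~\eqref{eq:loop} with $n=\sqrt q$ and $x_e=v_e/\sqrt q$. All edges visited by one loop touch a common primal cluster, and their duals touch a common dual cluster.

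\begin{proposition}\label{prop:ineq}
Let $1\le n\le2$. There is a constant $C$, depending only on an upper bound for the numbers $x_u$ and $1/x_u$, such that the following holds for all distinct vertices $u_1,\dots,u_4$.
\begin{enumerate}
\item We have $|\Cov(\omega_{u_1},\omega_{u_2})|\le C\tau(u_1,u_2)$.
\item Let $\mathcal E$ be the event that one loop visits $u_1,u_2,u_3,u_4$ in this cyclic order, or that one loop visits $u_1,u_2$ and a different loop visits $u_3,u_4$. Then
\begin{equation}\label{eq:four}
 \P(\mathcal E)\le C\big(\tau(u_1,u_2)\tau(u_3,u_4)+\tau(u_1,u_4)\tau(u_2,u_3)\big).
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Lorentzian polynomials}

\emph{Lorentzian polynomials} form a class of homogeneous polynomials with nonnegative coefficients, closed under limits and containing zero. We use only the following properties.
\begin{itemize}
\item[(L1)] A homogeneous polynomial with nonnegative coefficients is Lorentzian if it is \emph{stable}, that is, non-zero whenever all variables have positive imaginary part~\cite[Proposition~2.2]{BH20}.
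\item[(L2)] The class is preserved by setting a variable to zero, and by applying $\sum_ia_i\partial_i$ with $a_i\ge0$~\cite[Theorem~2.10, Corollary~2.11]{BH20}.
\item[(L3)] A multi-affine Lorentzian polynomial remains Lorentzian when its non-zero coefficients are raised to a power $p\in[0,1]$ (\cite[Theorem~1.7]{ALOV24}, \cite[Proposition~3.25]{BH20}).
\item[(L4)] The Hessian of a Lorentzian quadratic form has at most one positive eigenvalue.
\end{itemize}

\begin{lemma}\label{lem:triangle}
If $\sum_{1\le i<j\le4}c_{ij}y_iy_j$ is Lorentzian, then each of $\sqrt{c_{12}c_{34}}$, $\sqrt{c_{13}c_{24}}$, $\sqrt{c_{14}c_{23}}$ is at most the sum of the other two.
\end{lemma}

\begin{proof}
The Hessian has trace zero, so its determinant is nonpositive by (L4). If $a,b,c$ denote the three square roots, then this determinant equals
\[
 -(a+b+c)(-a+b+c)(a-b+c)(a+b-c).
\]
It would be positive if one of the triangle inequalities failed.
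\end{proof}

\subsection{Orientations with sources and sinks}

Given $S,T\subset V$, we say that a vertex has \emph{type $1$} if it lies in $S\setminus T$ and \emph{type $0$} if it lies in $T\setminus S$. It is a \emph{source} if it lies in neither set and a \emph{sink} if it lies in both. Let $N(S,T)$ be the number of orientations of the edges such that:
\begin{itemize}
\item At a vertex of type $i$, each pair of $\pi_i$ contains exactly one outgoing half-edge;
\item A source has three outgoing half-edges, and a sink has one.
\end{itemize}
If there are no sources or sinks, then the types form a configuration $\omega$ and $N(S,T)=2^{L(\omega)}$.

\begin{lemma}\label{lem:lorentz}
For $p\in[0,1]$, the polynomial
\[
 F_p:=\sum_{S,T:\,N(S,T)>0}N(S,T)^p\prod_{u\in S}s_u\prod_{u\in T}t_u
\]
is Lorentzian of degree $|V|$.
\end{lemma}

\begin{proof}
Attach a variable to each half-edge. At a vertex $u$ with half-edge variables $z_1,\dots,z_4$, consider
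\[
 \sum_{i<j<k}z_iz_jz_k+s_u(z_1+z_2)(z_3+z_4)+t_u(z_1+z_4)(z_2+z_3)+s_ut_u\sum_iz_i.
\]
This is the spanning tree polynomial of the complete graph on four vertices, with $z_1,\dots,z_4$ along a four-cycle and $s_u,t_u$ on the diagonals. By the matrix-tree theorem it is the determinant of a linear combination of positive semidefinite matrices, and hence stable. The product over $u\in V$ is Lorentzian of degree $3|V|$, by (L1).

For each of the $2|V|$ edges, with half-edge variables $z$ and $z'$, apply $\partial_z+\partial_{z'}$ and then set $z=z'=0$. This retains the monomials that contain exactly one half of each edge. Regarding that half as outgoing, we obtain $F_1$. Now apply (L2) and (L3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
Take $p=\log_2n$. Let $U=\{u_1,u_2\}$ in the first part and $U=\{u_1,\dots,u_4\}$ in the second. For each $u\notin U$, apply $x_u\partial_{s_u}+\partial_{t_u}$ to $F_p$ and set $s_u=t_u=0$. The result is a Lorentzian polynomial. Each of its coefficients prescribes a role (type, source, or sink) for each vertex of $U$, and equals
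\[
 \sum_{\omega\in\{0,1\}^{V\setminus U}}N^p\prod_{u\notin U}x_u^{\omega_u},
\]
with the convention $0^p=0$. Changing one coordinate of $\omega$ changes $L(\omega)$ by at most one. We obtain three estimates, with constants depending only on the bound on the weights.
\begin{itemize}
\item[(a)] With no source or sink, the coefficient lies between $cZ$ and $CZ$.
\item[(b)] With one source $u$ and one sink $u'$, the coefficient is at most $CZ\tau(u,u')$.

Indeed, the pairings at the other vertices produce closed loops and four paths with endpoints in $\{u,u'\}$. Hence $N\le2^{L(\omega)+4}$ for any extension of $\omega$ to $u$ and $u'$. If $N>0$, then one of the paths joins $u$ to $u'$, since otherwise $u$ would have exactly two outgoing half-edges.
\item[(c)] With sources $u_1,u_3$ and sinks $u_2,u_4$, the coefficient is at least $cZ\,\P(\mathcal E)$.

Indeed, if $\omega\in\mathcal E$, then the four visits cut the loop or loops in question into four arcs, each joining a source to a sink. Orient these arcs towards the sinks and all other loops arbitrarily. This gives $N\ge2^{L(\omega)-2}$.
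\end{itemize}

For the first part, the polynomial is a quadratic form in $s_{u_1},t_{u_1},s_{u_2},t_{u_2}$. Let $Z_{ij}$ be the coefficient in which $u_1,u_2$ have types $i,j$. Lemma~\ref{lem:triangle} and (b) give
\[
 \big|\sqrt{Z_{11}Z_{00}}-\sqrt{Z_{10}Z_{01}}\big|\le CZ\tau(u_1,u_2).
\]
The covariance equals $x_{u_1}x_{u_2}(Z_{11}Z_{00}-Z_{10}Z_{01})/Z^2$, so the claim follows from (a).

For the second part, set $t_{u_1}=t_{u_3}=0$ and differentiate in $t_{u_2}$ and $t_{u_4}$. This leaves a quadratic form $\sum_{i<j}c_{ij}s_{u_i}s_{u_j}$. By (a) and (c), we have $c_{13}c_{24}\ge cZ^2\P(\mathcal E)$. By (b),
\[
 c_{12}c_{34}\le CZ^2\tau(u_2,u_3)\tau(u_1,u_4),\qquad c_{14}c_{23}\le CZ^2\tau(u_3,u_4)\tau(u_1,u_2).
\]
Lemma~\ref{lem:triangle} now gives~\eqref{eq:four}.
\end{proof}

\section{The infinite-volume measure and a finite-size criterion}\label{sec:criterion}

Throughout this section, $1\le q\le4$.

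\subsection{Non-coexistence}

We need a form of Sheffield's theorem~\cite{She05} for measures that may not be ergodic.

\begin{lemma}\label{lem:noncoex}
Let $\nu$ be an $\Lat$-invariant measure on $\{0,1\}^E$ with finite energy. Suppose that $\nu$ satisfies the FKG inequality after conditioning on the states of any finite set of edges. Then, almost surely, the configuration and its dual do not both have an infinite cluster.
\end{lemma}

\begin{proof}
Suppose otherwise, and put $\eps=1/100$. By L\'evy's zero-one law, we can condition on finitely many edges to obtain a measure $\nu'$ under which both infinite clusters exist with probability at least $1-\eps$. Note that $\nu'\le C\nu$ for some $C<\infty$. Choose a disc $B$ around the origin that meets an infinite dual cluster with $\nu'$-probability at least $1-2\eps$.

By the Burton--Keane theorem~\cite{BK89} and finite energy, there is almost surely at most one infinite primal cluster, both before and after deleting the edges that meet $B$. For $z\in\Lat$, let $\mathcal U(z)$ be the event that the infinite cluster has a vertex in $B_m(z)$, and that all its vertices in $B_{m+1}(z)$ are connected within $B_{m'}(z)$. Since $\nu$ is invariant and $\nu'\le C\nu$, we can fix $m$ and $m'$ such that $\nu'(\mathcal U(z))\ge1-2\eps$ for \emph{all} $z\in\Lat$.

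Take a closed polygon $z_0,z_1,\dots,z_N=z_0$ in $\Lat$, with steps of length at most one, that winds once anticlockwise around the origin. Choose it so far away that the discs $B_{m'}(z_j)$ avoid $B$ and that, with $\nu'$-probability at least $1-2\eps$, all vertices of the infinite cluster in these discs are connected to each other off $B$.

Consider an open path in the infinite cluster that avoids $B$ and runs from $B_m(z_0)$ to $B_m(z_j)$. Close it up with two segments and the reversed polygon $z_j,\dots,z_0$. Let $A_j^+$ (resp.\ $A_j^-$) be the increasing event that some such path gives a nonnegative (resp.\ negative) winding number around the origin. Then
\[
 \nu'(A_j^+\cup A_j^-)\ge1-6\eps,\qquad \nu'(A_j^+\cap A_j^-)\le6\eps.
\]
The second bound holds because $A_j^+\cap A_j^-\cap\mathcal U(z_0)\cap\mathcal U(z_j)$ produces a closed open path that winds around $B$, and so separates $B$ from the infinite dual cluster.

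The event $\mathcal U(z_0)$ implies both $A_0^+$ and $A_N^-$. Hence $\nu'(A_0^+)\ge1-2\eps$ and $\nu'(A_N^+)\le8\eps$. Moreover, $A_j^+\cap\mathcal U(z_j)\cap\mathcal U(z_{j+1})\subset A_{j+1}^+$, so $\nu'(A_j^+)$ drops by at most $4\eps$ at each step. Thus $\nu'(A_j^+)\in[0.4,0.5]$ for some $j$, and then $\nu'(A_j^-)\ge0.44$. The FKG inequality gives $\nu'(A_j^+\cap A_j^-)>6\eps$, a contradiction.
\end{proof}

\subsection{Free and wired measures}

\begin{proposition}\label{prop:unique}
For every $\beta>0$, we have $\phi^0_\beta=\phi^1_\beta$.
\end{proposition}

\begin{proof}
Let $\mu_{N,\beta}$ be the measure~\eqref{eq:loop} on the medial graph of the torus $\G/N\Lat$, with $n=\sqrt q$ and $x_e=v_e/\sqrt q$. Let $\beta_N\to\beta$, and let $\mu$ be a subsequential limit of $\mu_{N,\beta_N}$. We claim that $\mu$ is a convex combination of $\phi^0_\beta$ and $\phi^1_\beta$.

On the torus, $L(\omega)-2k(\omega)-\sum_e\omega_e$ takes only two values, which differ by two. So the density of $\mu_{N,\beta_N}$ with respect to the usual random-cluster measure on the torus lies in $[1/q,q]$. Limits of the latter measures satisfy the hypotheses of Lemma~\ref{lem:noncoex}. Hence $\mu(F\cup F^*)=1$, where $F$ and $F^*$ are the events that there is no infinite primal and no infinite dual cluster, respectively.

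Property~\eqref{eq:markov} holds for $\mu$, because it holds on all large tori. The event $\{\Lambda^\circ\supset\Lambda_0\}$ tends to $F$ as first $\Lambda\nearrow E$ and then $\Lambda_0\nearrow E$. It follows that $\mu(\,\cdot\cap F)=\mu(F)\phi^0_\beta$. By duality, $\mu(\,\cdot\cap F^*)=\mu(F^*)\phi^1_\beta$. The claim follows, since two ergodic measures are either equal or mutually singular.

Suppose now that $\phi^0_\beta(\omega_e)<\rho<\phi^1_\beta(\omega_e)$ for some edge $e$. For $\beta'<\beta$, the claim gives
\[
 \limsup_N\mu_{N,\beta'}(\omega_e)\le\phi^1_{\beta'}(\omega_e)\le\phi^0_\beta(\omega_e)<\rho,
\]
and the opposite bound holds for $\beta'>\beta$. We can therefore choose $\beta_N\to\beta$ with $\mu_{N,\beta_N}(\omega_e)=\rho$ for all large $N$. Then $\mu=t\phi^1_\beta+(1-t)\phi^0_\beta$ with $0<t<1$. By the FKG inequality,
\[
 \Cov_\mu(\omega_e,\omega_{e+z})\ge t(1-t)\big(\phi^1_\beta(\omega_e)-\phi^0_\beta(\omega_e)\big)^2\qquad\text{for all }z\in\Lat.
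\]
By Proposition~\ref{prop:ineq}, the left side is at most $C$ times the $\mu$-probability that a primal path from $e$ and a dual path from $e^*$ both reach distance $|z|-1$. This tends to zero as $|z|\to\infty$ because $\mu(F\cup F^*)=1$, a contradiction. So the stochastically ordered measures $\phi^0_\beta$ and $\phi^1_\beta$ have the same edge marginals, and they coincide.
\end{proof}

Write $\phi_\beta$ for the common measure. It is weakly continuous in $\beta$. By Lemma~\ref{lem:noncoex}, all its loops are finite. Consequently its two-point function $\tau_\beta(e,e')$ is continuous in $\beta$, and~\eqref{eq:four} passes from $\phi^0_D$ to $\phi_\beta$.

\subsection{The finite-size criterion}

For an integer $r\ge1$, define
\[
 \Sigma_\beta(r):=\max_{e\in E}\sum_{e':\,r\le|e-e'|\le6r}\tau_\beta(e,e').
\]

\begin{proposition}\label{prop:simon}
We have $\inf_r\Sigma_{\beta_c}(r)>0$.
\end{proposition}

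\begin{proof}
All constants below are uniform for $\beta$ near $\beta_c$. Fix an edge $e$ and let $S_i:=\{g\in E:i\le|g-e|<i+1\}$. Averaging over $r\le i<2r$ and $3r\le j<4r$, we find $i,j$ such that
\[
 \sum_{g\in S_i,\,g'\in S_j}\big(\tau_\beta(e,g)+\tau_\beta(g,g')\big)\le C\Sigma_\beta(r).
\]
If $|e-e'|>4r$, then a loop from $e$ to $e'$ visits $S_i$ and then $S_j$ on its way. By~\eqref{eq:four},
\begin{align*}
 \tau_\beta(e,e')&\le C\sum_{g\in S_i,\,g'\in S_j}\big(\tau_\beta(e,g)\tau_\beta(g',e')+\tau_\beta(e,e')\tau_\beta(g,g')\big)\\
 &\le C'\Sigma_\beta(r)\max_{|g'-e|\le4r}\tau_\beta(g',e').
\end{align*}
Suppose that $C'\Sigma_{\beta_c}(r)<1/2$ for some $r$. By continuity, the same holds on an open interval $I\ni\beta_c$. Iterating the last display gives $\tau_\beta(e,e')\le2^{1-|e-e'|/(4r)}$ for all $\beta\in I$.

Let $\mathsf n$ be the number of loops that surround a fixed vertex. The probability that one of them leaves $B_R$ tends to zero as $R\to\infty$, uniformly on $I$. Hence $\mathsf n$ is finite, and $\phi_\beta(\mathsf n\text{ is even})$ is continuous on $I$. The cluster just outside these loops is infinite. It is primal if $\mathsf n$ is even and dual otherwise. By Lemma~\ref{lem:noncoex}, $\phi_\beta(\mathsf n\text{ is even})$ therefore equals $0$ for $\beta<\beta_c$ and $1$ for $\beta>\beta_c$, a contradiction.
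\end{proof}

\section{Crossings without symmetry}\label{sec:rsw}

This section proves Theorem~\ref{thm:rsw}. Here $q\ge1$ is arbitrary.

\subsection{Notation}

Suppose that the theorem fails. Then, for each $N\ge1$, there is a body $K_N\supset B_N$ that violates both alternatives with $c=1/N$. By John's theorem, some linear map sends $K_N$ to a body between $B_1$ and $B_2$. We apply this map to the whole picture. Edges and fundamental domains then have diameter $O(1/N)$. We write $\phi_U$ for the free measure on the edges of the $N$-th transformed lattice that lie in $U$. All limits in $N$ are taken along a fixed non-principal ultrafilter.

A sequence of increasing events is \emph{visible} if its $\phi_U$-probability has a positive limit for some bounded $U$. By monotonicity in $U$ and the FKG inequality, finite intersections of visible events are visible. So are their translates by bounded period vectors. By the choice of $K_N$,
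\begin{equation}\label{eq:nocircuit}
 \text{the existence of an open circuit around a fixed disc is not visible.}
\end{equation}

A \emph{continuum} is a non-empty compact connected subset of $\R^2$. Write $X^\eps$ for the open $\eps$-neighbourhood of $X$. Let $\mathcal A(X,\eps)$ be the event that some connected subset of the union of the open edges is at Hausdorff distance less than $\eps$ from $X$. Define two families of continua:
\begin{align*}
 \calF&:=\{X:\mathcal A(X,\eps)\text{ is visible for all }\eps>0\},\\
 \calF_0&:=\{X:\lim\phi_{X^\eps}(\mathcal A(X,\eps))>0\text{ for all }\eps>0\}\subset\calF.
\end{align*}
The family $\calF$ is closed under Hausdorff limits and under all translations of $\R^2$.

The continua in a compact set form a compact space. A random continuum in a fixed bounded region, defined on an event of probability bounded from below, thus has a limiting conditional law. If it is made of open edges under some $\phi_U$, then the support of this law lies in $\calF$. If it is an entire cluster, then the support lies in $\calF_0$. To see the latter, apply~\eqref{eq:markov} with $\Lambda$ the set of edges in $U\cap X^\eps$: a cluster within distance $\eps/2$ of $X$ lies in $\Lambda^\circ$, and $\phi^0_{\Lambda^\circ}$ is dominated by $\phi_{X^\eps}$.

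Since $K_N$ does not have $\eta$-thin clusters, we conclude that
\begin{equation}\label{eq:nonthin}
 \text{every non-zero linear form is non-constant on some $X\in\calF_0$.}
\end{equation}

\subsection{Gluing by the FKG inequality}

Call a direction \emph{bridged} if some $Z\in\calF$ lies in a closed half-plane whose boundary line has this direction, and meets that line in exactly two points.

\begin{lemma}\label{lem:fkg}
All segments of positive length in $\calF$ are parallel, and at most one direction is bridged. If the graph of a continuous function on an interval, in any orthogonal coordinates, belongs to $\calF$, then it is a segment.
\end{lemma}

\begin{proof}
Given two non-parallel segments in $\calF$, arrange two translates of each in the shape of the symbol $\#$. Open connected sets close to these four segments contain a circuit around a fixed disc, contrary to~\eqref{eq:nocircuit}.

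Next, let $Z\in\calF$ lie in $\{x\ge0\}$ and meet $\{x=0\}$ exactly at heights $0$ and $d>0$. Choose $\kappa>0$ such that $Z^\kappa\cap\{x\le\kappa\}$ lies within distance $d/10$ of these two points. On $\mathcal A(Z,\kappa)$ there is an open path in $Z^\kappa\cap\{x\ge\kappa\}$ with both endpoints on $\{x=\kappa\}$, at heights within $d/10$ of $0$ and $d$. The corresponding paths for $Z$ and $Z+(0,d/2)$ have interlacing endpoints, so they meet. Using finitely many translates, we obtain visible vertical crossings of rectangles of a fixed width and arbitrary height. Two bridged directions would again contradict~\eqref{eq:nocircuit}.

Finally, suppose that a graph in $\calF$ contains non-collinear points $p_1,p_2,p_3$, in this order. Its sub-arcs belong to $\calF$, as one sees by extracting crossings of vertical strips. Every line that strictly separates $p_2$ from $p_1$ and $p_3$ cuts off a sub-arc through $p_2$, so its direction is bridged. There are infinitely many such directions, which is impossible.
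\end{proof}

\subsection{Gluing by the Markov property}

\begin{lemma}\label{lem:glue}
Let $X\in\calF_0$ have a unique leftmost point $a$ and a unique rightmost point $b\ne a$. Then the vertical direction is bridged, or $\calF$ contains the graph of a continuous function that joins $a$ to $b$.
\end{lemma}

\begin{proof}
Write $x(\cdot)$ for the first coordinate and $S_\eps:=\{x(a)+\eps\le x\le x(b)-\eps\}$. Under $\phi_{X^\eps}$, the strip $S_\eps$ has an open left-right crossing with probability bounded from below. Let $Y_\eps$ lie in the support of the limiting law of the lowest crossing, and let $Y$ be a limit point of $Y_\eps$ as $\eps\to0$. Then $Y\in\calF$ and $\{a,b\}\subset Y\subset X$.

If $Y$ meets every vertical line at most once, then it is the required graph. Otherwise $Y$ contains two points that differ by $2v_0$, where $v_0=(0,d)$ and $d>0$. We show that the vertical direction is then bridged.

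Let $\delta>0$ be small. There is $\rho=\rho(\delta)$, tending to zero with $\delta$, such that all points of $X^{7\delta}$ with $x\le x(a)+7\delta$ lie in $B_\rho(a)$, and all points of $X^{7\delta}$ with $x\ge x(b)-7\delta$ lie in $B_\rho(b)$. Choose $\eps<\delta$ such that $Y_\eps$ is within distance $\delta$ of $Y$. Let $\gamma$ and $\gamma'$ be the lowest crossings in two independent samples of $\phi_{X^\eps}$, each conditioned to exist and to be within distance $2\delta$ of $Y$. The conditioning event has probability bounded from below in $N$.

\subsubsection*{Step 1: independent crossings meet}
Extend each crossing by two horizontal rays, to obtain curves $\bar\gamma$ and $\bar\gamma'$ that split the plane into an upper and a lower part. Suppose that $|v-v_0|\le5\delta$. Since $\rho$ is small compared with $d$, the rays of either of $\bar\gamma$ and $\bar\gamma'+v$ miss the other curve. So if $\gamma$ and $\gamma'+v$ are disjoint, then $\bar\gamma'+v$ lies strictly above $\bar\gamma$. The same holds with the roles of $\gamma$ and $\gamma'$ exchanged.

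The crossing $\gamma$ meets $\gamma+w$ for some $w$ with $|w-2v_0|\le4\delta$. Lying strictly above is a transitive relation. Hence, for every $v\in B_\delta(v_0)$,
\[
 \gamma'+v\text{ meets }\gamma,\qquad\text{or}\qquad\gamma+(w-v)\text{ meets }\gamma'.
\]
Both shifts lie in $B_{5\delta}(v_0)$. Integrating over $v$ and using the symmetry between $\gamma$ and $\gamma'$, we find a deterministic $v\in B_{5\delta}(v_0)$ such that $\gamma'+v$ meets $\gamma$ with probability at least $1/50$.

Replace $v$ by a period vector in the same fundamental domain. Then $\gamma'+v$ still comes within bounded graph distance of $\gamma$ with probability at least $1/50$. Put $U':=(X+v_0)^{7\delta}$. For a fixed crossing $\gamma_0$, let $\mathcal H(\gamma_0)$ be the event that an open path in $U'$ joins $B_\rho(a+v_0)$ to $\gamma_0$. The measure $\phi_{U'}$ dominates $\phi_{X^\eps+v}$. A path that reaches a bounded neighbourhood of $\gamma_0$ can be completed at bounded cost: condition on the edges outside that neighbourhood and use finite energy. Therefore
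\begin{equation}\label{eq:hit}
 \lim\E\big[\phi_{U'}(\mathcal H(\gamma))\big]>0.
\end{equation}

\subsubsection*{Step 2: both paths in one configuration}
Let $U$ be a disc containing $X^\eps$ and $U'$. Sample $\omega_1\sim\phi_{X^\eps}$ and $\omega\sim\phi_U$ one edge at a time from common uniform random variables, so that $\omega\ge\omega_1$. Reveal the edges in the order given by the exploration, from below, of the lowest crossing $\gamma$ of $\omega_1$. Stop when $\gamma$ has been found. At this point $\gamma$ is open in $\omega$, and each revealed edge has a piece of positive length in the region $H\subset S_\eps$ on or below $\gamma$.

The set $U'$ meets the sides of $S_\eps$ only in $B_\rho(a+v_0)\cup B_\rho(b+v_0)$, which is disjoint from $H$ for small $\delta$. Inside $U'$, the boundary of $H$ thus consists only of $\gamma$. Let $E'$ be the set of edges in $U'$ that are not contained in $H$. These edges have not been revealed, and they share only vertices of $\gamma$ with the other edges in $U'$. Hence the conditional law of $\omega$ on $E'$ dominates the measure on $E'$ with the vertices of $\gamma$ wired together. That measure in turn dominates the restriction of $\phi_{U'}$ to $E'$.

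The event $\mathcal H(\gamma)$ is increasing and depends only on $E'$. Its conditional probability for $\omega$ is therefore at least $\phi_{U'}(\mathcal H(\gamma))$. By~\eqref{eq:hit}, it is visible that an open connected subset of $(X\cup(X+v_0))^{7\delta}$ meets both $B_\rho(a)$ and $B_\rho(a+v_0)$. Letting $\delta\to0$, we obtain $Z\in\calF$ with
\[
 \{a,a+v_0\}\subset Z\subset X\cup(X+v_0).
\]
This continuum lies in $\{x\ge x(a)\}$ and meets the boundary line exactly at $a$ and $a+v_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rsw}}

Let $X\in\calF_0$ have more than one point. For all but countably many directions, each of the two supporting lines of $X$ in that direction touches $X$ at a single point. By Lemmas~\ref{lem:fkg} and~\ref{lem:glue}, after discarding one more direction, the segment between these two points belongs to $\calF$. All such segments are parallel to one direction $u$, which does not depend on $X$.

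Let the direction of the supporting lines tend to $u$. The two lines are joined by a bounded segment parallel to $u$, so the distance between them tends to zero. Hence $X$ lies in a line parallel to $u$. This contradicts~\eqref{eq:nonthin}. \qed

\section{Continuity of the phase transition}\label{sec:cont}

Fix $1\le q\le4$, a lattice, and periodic weights. For a finite set $D\subset E$, write $\E_D$ for expectation under $\phi^0_D$. For a loop $\ell$ and $A\subset D$, let $m_A=m_A(\ell)$ be the number of edges of $A$ that $\ell$ visits, and put $|\ell|:=m_D(\ell)$. We write $\ell\ni y$ if $\ell$ visits $y$.

\begin{proposition}[Thin clusters have short loops]\label{prop:moment}
There is $\eta>0$ with the following property. If there is a disc such that every body containing it has $\eta$-thin clusters, then
\[
 \E_D\sum_{\ell\ni y}|\ell|^3\le CR^{1/2}
\]
for some $C<\infty$,all $R\ge1$, all edge sets $D$ contained in a disc of radius $R$, and all $y\in D$.
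\end{proposition}

The proof occupies the next three subsections. Fix an integer $k$ with $(k/2)^{1/6}\ge1730$. We choose $\eta\le1/(8k)$ at the end, in terms of $k$ and the constant in~\eqref{eq:four} only.

\subsection{A chain of norms}

Write $\|\cdot\|_K$ for the norm with unit ball $K$.

\begin{lemma}\label{lem:slice}
Under the hypothesis of Proposition~\ref{prop:moment}, there is $R_0$ with the following property. For every body $K\supset B_1$ of diameter larger than $R_0$, there is a linear form $f$ such that $\max_Kf=1$, $\max_{B_1}f\le1/k$, and
\begin{equation}\label{eq:bad}
 \phi^0_D\big(\text{some cluster $\mathcal C$ satisfies }\osc_{\mathcal C}f>\tfrac1{2k}\big)\le\eta
\end{equation}
for all $D$ of $\|\cdot\|_K$-diameter at most $3$.
\end{lemma}

\begin{proof}
Choose $w\ge k$ such that all bodies containing $B_w$ have $\eta$-thin clusters. If $K\supset B_w$, apply this to $4K$. Each $D$ lies in a translate of $4K$ by a period vector, and the event in~\eqref{eq:bad} is increasing. Moreover, $\max_{B_1}f\le1/w$.

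Otherwise, each $D$ lies in a strip of width $8w$. Let $\Delta$ be the diameter of $K$, and let $f$ be the normalised coordinate along a diameter, so that $\max_{B_1}f=2/\Delta$. The event in~\eqref{eq:bad} requires a cluster of diameter at least $\Delta/(4k)$. By finite energy, this has probability at most $C\Delta e^{-c\Delta}$, with $c,C>0$ depending on $w$ and $k$. It suffices to take $R_0$ large.
\end{proof}

Start from the body $B_{2R}$. As long as the current body $K$ has diameter larger than $R_0$, replace it by $K\cap\{|f|\le1/k\}$, with $f$ as in Lemma~\ref{lem:slice}. The new body contains $B_1$, and by convexity its area is at most $2/k$ times that of $K$. The procedure thus stops after $J$ steps, where
\begin{equation}\label{eq:steps}
 (k/2)^J\le4R^2.
\end{equation}
Label the bodies in increasing order as $K_0\subset\dots\subset K_J=B_{2R}$, and let $f_i$ be the form associated with $K_i$. The corresponding norms satisfy
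\begin{equation}\label{eq:norms}
 \|z\|_{i-1}=\max\{\|z\|_i,\,k|f_i(z)|\}.
\end{equation}

Call a set of edges \emph{$i$-small} if its $\|\cdot\|_i$-diameter is at most one. An \emph{$i$-pair} is a pair $(A,B)$ of $i$-small sets such that $A\cup B$ is $(i+1)$-small, and such that $f_{i+1}(A)$ and $f_{i+1}(B)$ are at distance at least $1/k$. By~\eqref{eq:norms}, the level lines of $f_{i+1}$ cut any $(i+1)$-small set into $k$ \emph{slices}, each of which is $i$-small. Two slices that are neither equal nor adjacent form an $i$-pair.

\subsection{Two moment inequalities}

Let $M_D(i)$ be the least number such that
\[
 \E_D\sum_{\ell\ni y}m_A^3\le M_D(i)\,\E_D\sum_{\ell\ni y}m_A
 \qquad\text{for all $y\in D$ and all $i$-small $A\subset D$.}
\]
Sets that are $0$-small have bounded cardinality. Hence $M_D(0)\le M_0$, where $M_0$ depends on $R_0$ but not on $D$ or $R$. Define also
\[
 Y_{A,B}:=\sum_\ell m_Am_B,\qquad
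 \Gamma_D(i):=\max\{\E_DY_{A,B}:(A,B)\text{ is an $i$-pair in }D\}.
\]
Note that $\sum_{e\in A,\,e'\in B}\tau(e,e')\le\E_DY_{A,B}$, where $\tau$ refers to $\phi^0_D$.

\begin{lemma}\label{lem:moments}
There is $C_1$, depending only on the constant in~\eqref{eq:four}, such that for all $i<J$ and all $i$-pairs $(A,B)$ in $D$,
\begin{align}
 M_D(i+1)&\le864\,M_D(i)+C_1k^5\,\Gamma_D(i),\label{eq:M}\\
 \big(\E_DY_{A,B}^2\big)^{1/2}&\le C_1\big(M_D(i)+\Gamma_D(i)\big).\label{eq:Y}
\end{align}
\end{lemma}

\begin{proof}
For~\eqref{eq:M}, cut an $(i+1)$-small set $A$ into $k$ slices, and let $m_1,\dots,m_k$ be the numbers of edges that a given loop visits in them. Call two indices \emph{far} if they differ by at least two. Choose $r$ maximising $m_r$. Among the indices far from $r$, choose $s$ maximising $m_s$. Among the indices far from both, choose $t$ maximising $m_t$. Then $m_A\le6m_r+km_t$ and $m_t^3\le m_rm_sm_t$. It follows that
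\[
 m_A^3\le864\sum_rm_r^3+4k^3\sum_{r,s,t\text{ pairwise far}}m_rm_sm_t.
\]
Sum over $\ell\ni y$ and take expectations. The first term contributes at most $864\,M_D(i)\,\E_D\sum_{\ell\ni y}m_A$.

For the second term, let $e_1,e_2,e_3$ be distinct edges. By~\eqref{eq:four}, the probability that one loop visits $e_1,e_2,e_3$, and $y$ is at most
\[
 C\big(\tau(e_1,e_2)\tau(e_3,y)+\tau(e_1,e_3)\tau(e_2,y)+\tau(e_2,e_3)\tau(e_1,y)\big).
\]
This bound also holds when $y\in\{e_1,e_2,e_3\}$, because $\tau(y,y)=1$. Summing over edges in pairwise far slices, we see that the second term contributes at most
\[
 Ck^5\,\Gamma_D(i)\sum_{e\in A}\tau(e,y)\le Ck^5\,\Gamma_D(i)\,\E_D\sum_{\ell\ni y}m_A.
\]
This proves~\eqref{eq:M}.

For~\eqref{eq:Y}, abbreviate $M=M_D(i)$ and $\Gamma=\Gamma_D(i)$. Summing the definition of $M$ over $y\in B$ gives $\E_D\sum_\ell m_A^3m_B\le M\Gamma$. The same holds with $A$ and $B$ exchanged. Hence
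\[
 \E_D\sum_\ell m_A^2m_B^2\le M\Gamma.
\]
The rest of $Y_{A,B}^2$ counts tuples $(\ell,\ell',a,a',b,b')$ such that $\ell\ne\ell'$, the loop $\ell$ visits $a\in A$ and $b\in B$, and the loop $\ell'$ visits $a'\in A$ and $b'\in B$.

By~\eqref{eq:four}, the tuples with $a\ne a'$ and $b\ne b'$ contribute at most $C\Gamma^2$ to the expectation. At most two loops visit each edge, so the number of tuples with $a=a'$ is at most $\sum_\ell m_Am_B^2\le\sum_\ell m_A^2m_B^2$. The case $b=b'$ is the same. Altogether, $\E_DY_{A,B}^2\le3M\Gamma+C\Gamma^2$.
\end{proof}

\subsection{Induction on the domain}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Let $\mathcal D_j$ be the class of edge sets of $\|\cdot\|_j$-diameter at most $3$. Put $V_0:=0$ and
\[
 V_j:=\sup_{D\in\mathcal D_j}\ \max_{i<j}\ 865^{-i}\,\Gamma_D(i)<\infty,\qquad 1\le j\le J.
\]
By~\eqref{eq:M} and induction on $i$,
\begin{equation}\label{eq:MV}
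 M_D(i)\le865^i(M_0+C_1k^5V_j)\qquad\text{for all }D\in\mathcal D_j\text{ and }i\le j.
\end{equation}

Fix $j\ge1$, a set $D\in\mathcal D_j$, and an $i$-pair $(A,B)$ in $D$ with $i<j$. Let $\mathcal G$ be the event that every cluster satisfies $\osc_{\mathcal C}f_j\le1/(2k)$. By~\eqref{eq:bad}, it fails with probability at most $\eta$. We claim that
\begin{equation}\label{eq:good}
 \E_D[Y_{A,B};\mathcal G]\le865^iV_{j-1}.
\end{equation}
Note that $f_j$ varies by at most $1/(10k)$ along an edge. If $i=j-1$, then on $\mathcal G$ no cluster touches both $A$ and $B$, so $Y_{A,B}=0$.

If $i\le j-2$, then $A\cup B$ is $(j-1)$-small, so $f_j(A\cup B)$ lies in an interval of length $1/k$. Let $\Lambda$ be the set of edges of $D$ on which $f_j$ is within $1/k$ of this interval. By~\eqref{eq:norms}, every subset of $\Lambda$ belongs to $\mathcal D_{j-1}$. On $\mathcal G$, the set $\Lambda^\circ$ contains $A\cup B$ and every cluster that touches $A\cup B$. Thus $Y_{A,B}$ is unchanged when the configuration is restricted to $\Lambda^\circ$. By~\eqref{eq:markov}, the left side of~\eqref{eq:good} is at most $\E_D[\Gamma_{\Lambda^\circ}(i)]$. This proves the claim.

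On the complement of $\mathcal G$ we use the Cauchy--Schwarz inequality, \eqref{eq:Y}, and~\eqref{eq:MV}. Together with~\eqref{eq:good}, this yields
\[
 V_j\le V_{j-1}+C_1\sqrt\eta\,\big(M_0+(C_1k^5+1)V_j\big).
\]
Choose $\eta$ such that $C_1\sqrt\eta\,(C_1k^5+1)\le1/2$. This choice does not depend on $M_0$. Then $V_j\le2V_{j-1}+M_0$, and so $V_J\le2^JM_0$.

A set $D$ contained in a disc of radius $R$ is $J$-small. By~\eqref{eq:MV}, \eqref{eq:steps}, and the choice of $k$,
\[
 \E_D\sum_{\ell\ni y}|\ell|^3\le C\,1730^J\,\E_D\sum_{\ell\ni y}|\ell|\le C'R^{1/3}\Big(\E_D\sum_{\ell\ni y}|\ell|^3\Big)^{1/3}.
\]
The last step also uses H\"older's inequality. The proposition follows.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:circuits}}

\begin{lemma}\label{lem:decay}
Suppose that $\phi^0$ has no infinite cluster, and that the conclusion of Proposition~\ref{prop:moment} holds. Then the quantity $\Sigma(r)$, computed under $\phi^0$, tends to zero as $r\to\infty$.
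\end{lemma}

\begin{proof}
The outer boundary of a cluster of diameter at least $R$ is a loop that visits at least $R$ open edges. If $D$ lies in a disc of radius $3R$, then the $\phi^0_D$-probability that such a cluster exists is at most
\[
 R^{-4}\,\E_D\sum_\ell|\ell|^4=R^{-4}\sum_{y\in D}\E_D\sum_{\ell\ni y}|\ell|^3\le CR^{-3/2}.
\]
By~\eqref{eq:markov}, the same bound holds for the $\phi^0$-probability that the cluster of a given vertex has diameter in $[R,2R]$. All clusters are finite. Summing over dyadic scales, we see that this cluster has diameter at least $R$ with probability at most $CR^{-3/2}$.

Fix an edge $e$, put $R=r^2$, and let $\Lambda$ be the set of edges in $B_{3R}(e)$. Suppose that the clusters of both endpoints of $e$ have diameter less than $R$. Then $e\in\Lambda^\circ$, and the loops through $e$ are loops of the configuration on $\Lambda^\circ$. Degrees are bounded, so such a loop visits at most $C|\ell|$ edges of $E$, where $|\ell|$ is counted in $\Lambda^\circ$. If the loop reaches distance $r$, then $|\ell|\ge cr$. Using~\eqref{eq:markov} once more, we obtain
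\[
 \Sigma(r)\le Cr^2R^{-3/2}+Cr^{-2}R^{1/2}=2Cr^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two measures agree by Proposition~\ref{prop:unique}. Suppose that the dual configuration has an infinite cluster under $\phi_{\beta_c}$. Then the primal configuration has none, by Lemma~\ref{lem:noncoex}. Moreover, the probability that an open circuit surrounds $B_m$ tends to zero as $m\to\infty$. This holds uniformly over the measures $\phi^0_D$, since they are dominated by $\phi_{\beta_c}$.

Take $\eta$ from Proposition~\ref{prop:moment}. By Theorem~\ref{thm:rsw}, every body that contains a sufficiently large disc has $\eta$-thin clusters. Proposition~\ref{prop:moment} and Lemma~\ref{lem:decay} then give $\Sigma_{\beta_c}(r)\to0$, which contradicts Proposition~\ref{prop:simon}.

The dual model has the same loops, and hence the same function $\Sigma$. The same argument, applied on $\G^*$ with the dual weights, therefore excludes an infinite primal cluster.
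\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
By Theorem~\ref{thm:main}, all clusters are finite at $\beta_c$. In view of Lemma~\ref{lem:decay} and Proposition~\ref{prop:simon}, the hypothesis of Proposition~\ref{prop:moment} must fail. So there are bodies that contain arbitrarily large discs and do not have $\eta$-thin clusters. Applying Theorem~\ref{thm:rsw} to them proves the claim, with $c^2$ in place of $c$.
\end{proof}

\end{document}
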